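\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ol}{\overline}
\newcommand{\Lt}{\lvert\log|t|\rvert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The base of a Lagrangian fibration degenerates torically}
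\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study one-parameter degenerations of hyperk\"ahler manifolds with a Lagrangian
fibration over \(\PP^n\). We prove that after a base change, the whole essential
skeleton restricts to monomial valuations in a single system of homogeneous
coordinates, with weights filling a convex polytope. Hence the base of every fibered
minimal model is toric. When the degeneration has infinite monodromy, we classify
the limits of the period map. They are governed by products of Weyl groups of types
\(A\) and \(B\).
\end{abstract}

\maketitle

\section{Introduction}

Compact hyperk\"ahler manifolds are one of the building blocks of K\"ahler manifolds
with trivial canonical bundle, and Lagrangian fibrations have become the main tool
for studying them. By the recent proofs of the SYZ conjecture \cite{EM,OAsyz}, every
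deformation class with \(b_2\geq5\) contains a manifold \(X\) with a Lagrangian
fibration \(f:X\to B\).

A single fibration is very constrained. Write \(\dim X=2n\). The smooth fibers are
Abelian varieties \cite{Mat99}. Hwang \cite{Hwa} proves that \(B\simeq\PP^n\) if
\(B\) is smooth, and smoothness is established in \cite{OAbase}; see also \cite{Kim}.
The period map is constant or generically finite \cite{Bak}. In the second case
Varvak shows that the monodromy is irreducible over \(\C\) \cite{Var}, and he
determines the possible Mumford--Tate groups in \cite{Var2}. In this paper we ask
how much of this rigidity survives at the boundary of the moduli space.

\begin{definition}
Let \(C\) be a smooth complex algebraic curve with a point \(0\), a local parameter
\(t\) at \(0\), and function field \(K\). A \textbf{degeneration} is a smooth
projective family of hyperk\"ahler manifolds \(X_t\) over
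\(C^*=C\smallsetminus\{0\}\), with a morphism to \(\PP^n\times C^*\) which is a
Lagrangian fibration on each \(X_t\). We denote its generic fiber by
\(f:X\to\PP^n_K\). Let \(N\) be the logarithm of a unipotent power of the monodromy
on \(H^2(X_t)\). The degeneration has \textbf{type I} if \(N=0\), \textbf{type II}
if \(N\neq0=N^2\), and \textbf{type III} if \(N^2\neq0\).
\end{definition}

A degeneration has many minimal models. What they have in common is the essential
skeleton \(\Sk(X)\) of Kontsevich and Soibelman \cite{KS,MN}. This is a compact
polyhedral set of valuations, which includes the components of the central fiber of
every minimal model. Restricting them to the function field of the base gives a set
\(f(\Sk X)\) of valuations on \(\PP^n_K\). The simplest valuations there are the
\textbf{monomial} ones, attached to homogeneous coordinates \(x\) and a weight
\(a\in\R^{n+1}/\R(1,\dots,1)\) by
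\[
v_{x,a}\Big(\sum_I c_Ix^I\Big)=\min_I\big(\val(c_I)+\langle I,a\rangle\big).
\]
Projective space has a great many degenerations, and for a general map from a
Calabi--Yau manifold to \(\PP^n\) the image of the skeleton is not monomial in any
coordinates (Example \ref{ex-conic}). Our main result is that Lagrangian fibrations
behave as well as possible.

\begin{theorem}[=Theorem \ref{thm-toric}]\label{intro-toric}
Let \(f:X\to\PP^n_K\) be a degeneration. After a finite base change, there are
homogeneous coordinates \(x\) and a rational convex polytope \(\Sigma\) such that
\[
f(\Sk X)=\{v_{x,a}: a\in\Sigma\}.
\]
\end{theorem}

There is no assumption on the dimension, the deformation type, the second Betti
number, or the singular fibers. In geometric terms, we get a version of Hwang's
theorem for degenerate fibrations.

\begin{corollary}[=Corollary \ref{cor-base}]
Suppose that \(f\) extends to a morphism from a minimal model of \(X\) onto a normal
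variety \(\mathcal B\), projective over \(C\). After a finite base change and
normalization, \(\mathcal B\) is a toric degeneration of \(\PP^n\) near \(0\). In
type I it is \(\PP^n\times C\).
\end{corollary}

Next we describe what happens to the fibers. Let \(\theta_1,\dots,\theta_r\) be
Siegel modular forms of even weight \(k\) which embed the Satake compactification of
the moduli space of the polarized fibers. Evaluating them on the fibers gives forms
\(P_1,\dots,P_r\) of degree \(k(n+1)\) on \(\PP^n_K\), and \([P_1:\dots:P_r]\) is
the period map. For \(n=1\) one can take \(g_2^3\) and \(g_3^2\), where \(g_2,g_3\)
are the Weierstrass coefficients. The limits of these forms are built from the
following pieces.

\begin{definition}
Let \(E\) be an elliptic curve and \(m\geq1\). The \textbf{Weyl covers} of types
\(A_m\) and \(B_m\) are the quotient maps
\[
\ker\big(E^{m+1}\xrightarrow{+}E\big)\longrightarrow\PP^m,
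\qquad E^m\longrightarrow\mathrm{Sym}^m(E/\pm1)=\PP^m
\]
by the groups \(\mathfrak S_{m+1}\) and \((\Z/2)^m\rtimes\mathfrak S_m\). A
\textbf{Weyl form} in \(m+1\) variables is an equation for the reduced branch
divisor of a Weyl cover; it has degree \(2(m+1)\). The Weyl form in one variable
\(x\) is \(x^2\), with trivial group.
\end{definition}

In type \(A_m\) the branch divisor is dual to an elliptic normal curve. In type
\(B_m\) it is the discriminant of binary forms together with four hyperplanes.

\begin{theorem}[=Theorem \ref{thm-limits}]\label{intro-limits}
Suppose that the degeneration has type II or III. Let \(d=\dim\Sigma\), and rescale
the coordinates so that \(0\) is a general rational point of the relative interior
of \(\Sigma\). Then the coordinates fall into \(d+1\) blocks, and there are Weyl
forms \(D_0,\dots,D_d\), one in each block, such that
\[
P_j|_{t=0}=c_j\,(D_0\cdots D_d)^{k/2}
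\]
for constants \(c_j\) which are not all zero. Moreover:
\begin{itemize}
\item[(a)] In type III we have \(d=n\), so the limit is \(c_j(x_0\cdots x_n)^k\),
and the general fiber degenerates to a torus.
\item[(b)] In type II the general fiber acquires toric rank \(n-d\). The monodromy
group of its vanishing cycles is the product of the Weyl groups of the \(D_i\).
\end{itemize}
\end{theorem}

The closest earlier work concerns \(n=1\). There Odaka and Oshima \cite[\S7]{OO}
identify the boundary of the moduli space of elliptic K3 surfaces with two curves of
Weierstrass models, and these are the two patterns allowed by Theorem
\ref{intro-limits}. On \(\PP^1\) every divisorial valuation is monomial in some
coordinates, so the main difficulty does not arise. In higher dimension, Koll\'ar,
Laza, Sacc\`a, and Voisin \cite{KLSV} study the dimension and cohomology of
\(\Sk(X)\). Blum and Liu \cite{BL} construct bases of sections of an ample line
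bundle on a Calabi--Yau variety which diagonalize all valuations of the skeleton.
Theorem \ref{intro-toric} gives such a basis for \(f^*\cO(1)\), with the much
stronger property that its monomials diagonalize the sections of every power.

The heart of the proof is the following statement.

\begin{proposition}[=Proposition \ref{prop-linear}]
In any homogeneous coordinates, the center of a divisorial point of \(\Sk(X)\) on
the central fiber \(\PP^n\) is a linear subspace.
\end{proposition}

As in \cite{Var}, and in the proofs of Hwang's theorem in \cite{BS,LT}, we identify
the tangent bundle of the base with the Hodge bundle. This gives all of its exterior
powers Nakano semipositive metrics. If a center of dimension \(z\) had degree at
least two, \(L^2\) estimates would produce a nonzero section of
\(\Omega^z_{\PP^n}(z)\), contradicting Bott's formula.

\begin{remark}
These results do not classify hyperk\"ahler manifolds. We also do not determine the
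shape of \(\Sigma\), nor which of the limits in Theorem \ref{intro-limits} occur for
a given deformation type.
\end{remark}

\subsection*{Notation and conventions}
We freely shrink \(C\) and replace it by finite covers.
\begin{itemize}
\item \(\Delta\subseteq C\) a small disk around \(0\), with coordinate \(t\)
\item \(\val\) an extension of \(\ord_0\) to \(\ol K\), with valuation ring \(O\)
\item \(v_x=v_{x,0}\) the Gauss valuation of coordinates \(x\) defined over \(\ol K\)
\item \(\Omega=\sum_i(-1)^ix_i\,dx_0\wedge\cdots\widehat{dx_i}\cdots\wedge dx_n\)
\item \(\sigma\) the symplectic form, and \(q\) the Beauville--Bogomolov--Fujiki form
\item \(\nu=0,1,2\) in types I, II, III respectively
\item \(\cH\) the Hodge bundle of holomorphic one-forms on the smooth fibers of \(f\)
\end{itemize}

\section{Review of Essential Skeleta and Hodge Metrics}

A \textbf{model} of \(X\) is a smooth variety \(\cX\), projective over \(C\), which
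extends the family and whose central fiber \(\cX_0\) has simple normal crossing
support. It is \textbf{adapted} to coordinates \(x\) if they define a morphism
\(F:\cX\to\PP^n\times C\). Any model is dominated by an adapted one.

After a base change there is a model with reduced central fiber. We scale \(\sigma\)
once and for all so that it generates the direct image of
\(\Omega^2_{\cX/C}(\log\cX_0)\). It is then a relative logarithmic form on every
model, also after further base changes.

\begin{definition}
A component of \(\cX_0\) is \textbf{essential} if the logarithmic form \(\sigma^n\)
does not vanish along it. At each stratum where \(m+1\) essential components meet,
the valuations with \(v(t)=1\) which are monomial in their local equations form an
\(m\)-simplex. The union of these simplices is the \textbf{essential skeleton}
\(\Sk(X)\).
\end{definition}

We use the following standard facts \cite{MN,BJ}. The skeleton does not depend on
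the model. Since there is a semistable model, it is also unchanged by base change.
For each nonzero rational function \(g\), the function \(v\mapsto v(g)\) is
continuous and rational piecewise affine on \(\Sk(X)\). Each rational point is,
after a base change, the order of vanishing along an essential component of
multiplicity one in some model.

\begin{lemma}[cf.\ \cite{KLSV}]\label{lem-dim}
The skeleton is non-empty of dimension \(n\nu\).
\end{lemma}

\begin{proof}
The form \(\sigma\) generates the canonical extension of \(H^{2,0}\), so
\(q(\sigma,\ol\sigma)\asymp\Lt^\nu\) by \cite{Sch}. The Fujiki relation gives
\(\int_{X_t}|\sigma^n|^2\asymp\Lt^{n\nu}\). In local coordinates on a model, this
integral tends to zero if no component is essential, and otherwise grows like
\(\Lt^{\dim\Sk(X)}\).
\end{proof}

Let \(\kappa\) be a K\"ahler form on a model, with integral class. It polarizes the
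smooth fibers of \(f\). Up to a constant the polarization does not depend on
\(\kappa\), because \(H^2(X_t)\) restricts with rank one to a fiber \cite{Mat16}.
Away from the discriminant, contraction with \(\sigma\) is an isomorphism
\(T_{\PP^n}\simeq\cH\). We use it to transport the Hodge norm \(\|\cdot\|\) to
vectors and covectors on the base. The resulting metric \(\omega_t\) on the
complement of the discriminant of \(X_t\) is the special K\"ahler metric.

\begin{lemma}\label{lem-metric}
\leavevmode
\begin{itemize}
\item[(i)] Each \(\bigwedge^c\cH\) is Nakano semipositive on the complement of the
discriminant in \(\PP^n\times C^*\).
\item[(ii)] If \(g\) is a local holomorphic function on \(\PP^n\), then \(\|dg\|^2\)
is plurisubharmonic. It is locally bounded near every point with \(t\neq0\),
including points of the discriminant.
\item[(iii)] For curves \(\Gamma\subseteq\PP^n\) of bounded degree which are not
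contained in the discriminant, \(\int_\Gamma\omega_t=O(\Lt^\nu)\).
\end{itemize}
\end{lemma}

\begin{proof}
The bundle \(\bigwedge^c\cH\) is the smallest step of the Hodge filtration on
\(H^c\) of the fibers. So (i), and the first half of (ii), follow from Griffiths'
curvature formula \cite{Gri}.

The covector \(dg\) corresponds to the Hamiltonian vector field of \(f^*g\), which
is holomorphic on the singular fibers as well. Up to a constant, \(\|dg\|^2\) is the
squared length of this field for the flat metric in the class of \(\kappa\) on the
fiber. This is the average over the fiber of its squared length for \(\kappa\), and
so it is locally bounded.

Finally, \(\int_\Gamma\omega_t\) is at most a constant times
\(\int_{f^{-1}\Gamma}\sigma\ol\sigma\kappa^{n-1}\). By the Fujiki relation, this is
a constant times \(\deg\Gamma\cdot q(\sigma,\ol\sigma)\).
\end{proof}

\section{Centers of Essential Divisors}

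We now prove the key proposition. The method of concentrating a singular metric at
one point is the one used for Fujita-type problems, as in \cite{AS}. Here we apply
it to a Hodge bundle on the total space of the degeneration.

\begin{proposition}\label{prop-linear}
Let \(\cX\) be a model adapted to coordinates \(x\), and let \(E\) be an essential
component of multiplicity one. Then \(Z=F(E)\) is a linear subspace of
\(\PP^n\times\{0\}\).
\end{proposition}

\begin{proof}
Suppose not. Then \(z=\dim Z\geq1\) and \(\deg Z\geq2\). Put \(c=n-z\).

\smallskip\noindent
\emph{Step 1: choice of a point.} Choose general linear forms
\(h_1,\dots,h_{z-1}\) with complex coefficients. By Bertini's theorem they cut out
on \(Z\) an integral curve \(\Gamma\) of degree at least two, and their pullbacks
form a normal crossing divisor together with \(\cX_0\). On a dense open subset of
\(E\), disjoint from the other components, \(\sigma\) restricts to a symplectic form
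and \(F\) is a submersion onto an open set of smooth points of \(Z\). Choose a point
\(\xi\) in this subset whose image \(p\) is a general point of \(\Gamma\).

Trivialize \(\cO(1)\) near \(p\), and pick a local function \(u\) such that
\(h_1,\dots,h_{z-1},u\) are coordinates on \(Z\) centered at \(p\). If \(e\) is a
local equation for \(E\), then \(e,h_1,\dots,h_{z-1},u\) are part of a coordinate
system on \(\cX\) at \(\xi\). Set
\[
\eta=dh_1\wedge\cdots\wedge dh_{z-1}\wedge du.
\]
Functions on the base Poisson commute on each \(X_t\), and by continuity they do so
on \(E\). Thus \(dh_1,\dots,dh_{z-1},du\) span a \(z\)-dimensional isotropic
subspace of \(T^*_\xi E\). Completing them to a symplectic basis shows that
\begin{equation}\label{eq-nonzero}
(\sigma^c\wedge F^*\eta)|_E\neq0\quad\text{at }\xi.
\end{equation}

\smallskip\noindent
\emph{Step 2: choice of a metric.} For large even \(m\), the line bundle
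\(\cO_\Gamma(m)(-\tfrac{3m}2p)\) has degree at least \(m/2\). So it is globally
generated, and its sections lift to \(\PP^n\). Adding equations for \(\Gamma\), we
find forms \(g_j\) of degree \(m\) whose only common zero is \(p\), and which vanish
at \(p\) to order at least \(3m/2\) along \(\Gamma\). Fix \(0<\epsilon<1/(6mz)\) and
define a singular metric \(e^{-\psi}\) on \(\cO(z)\) over \(\PP^n\times\Delta\) by
\begin{align*}
\psi={}&(1-\epsilon)\Big(\log|t|^2+\sum_i\log|h_i|^2\Big)
+\frac5{6m}\log\Big(\sum_j|g_j|^2+|t|^2|x|^{2m}\Big)\\
&+\rho\log|x|^2+|t|^2,
\end{align*}
where \(\rho=z-(z-1)(1-\epsilon)-\tfrac56>0\). Its curvature dominates the K\"ahler
form \(\omega=i\partial\ol\partial(\rho\log|x|^2+|t|^2)\).

Let \(\mathcal U\subseteq\PP^n\times\Delta\) be a Stein open set obtained by
removing a hypersurface which contains the central fiber, the discriminant, and the
zeros of the \(h_i\). On \(\mathcal U\), the map
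\(\beta\mapsto\sigma^c\wedge F^*\beta\wedge dt\) is an isomorphism
\[
\Omega^z_{\PP^n}(z)\simeq K_{\mathcal U}\otimes\textstyle\bigwedge^c\cH\otimes\cO(z).
\]
Integrating over the fibers of \(F\) shows that, up to a constant, the \(L^2\) norm
for the Hodge metric and \(e^{-\psi}\) is
\begin{equation}\label{eq-norm}
I(\beta)=\int_{F^{-1}\mathcal U}|\sigma^c\wedge F^*\beta\wedge dt|^2_\kappa\;
e^{-\psi}\,dV_\kappa .
\end{equation}

\smallskip\noindent
\emph{Step 3: the integral \(I(\eta)\) diverges at \((p,0)\) and nowhere else.} The
form \(\sigma^c\wedge F^*\eta\wedge dt/t\) has logarithmic poles along \(\cX_0\).
Away from \(F^{-1}(p,0)\), the integrand in \eqref{eq-norm} is locally bounded by a
constant times its squared norm times \(|t|^{2\epsilon}\prod|h_i|^{2\epsilon-2}\).
This is locally integrable, since the divisors involved have normal crossings.

Near \(\xi\) we have \(|t|\asymp|e|\) and
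\(|g_j|\lesssim|e|+\sum|h_i|+|u|^{3m/2}\). By \eqref{eq-nonzero}, on the region
\(|e|,|h_i|\leq|u|^{3m/2}\) the integrand is at least a constant times
\[
|e|^{2\epsilon-2}\prod_i|h_i|^{2\epsilon-2}\,|u|^{-5/2}.
\]
Integrating in \(e\) and the \(h_i\) leaves \(|u|^{3mz\epsilon-5/2}\). The exponent
is less than \(-2\), so the integral diverges.

\smallskip\noindent
\emph{Step 4: the contradiction.} Let \(\chi\) be a cutoff function which equals
\(1\) near \((p,0)\). By Step 3, the form \(\ol\partial(\chi\eta)\) is square
integrable on \(\mathcal U\). By Lemma \ref{lem-metric}(i), the curvature of
\(\bigwedge^c\cH\otimes\cO(z)\) is at least \(\omega\otimes\mathrm{id}\) in the
sense of Nakano. On a Stein manifold, this positivity lets us solve
\(\ol\partial\) in \(L^2\) for forms of top holomorphic degree
\cite[VIII, Theorem 6.1]{Dem}. So there is a section \(\beta\) with
\(\ol\partial\beta=\ol\partial(\chi\eta)\) and \(I(\beta)<\infty\). The section
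\(s=\chi\eta-\beta\) of \(\Omega^z_{\PP^n}(z)\) is holomorphic on \(\mathcal U\),
and it is nonzero because \(I(\chi\eta)=\infty\).

Near a point with \(t\neq0\), the weight \(e^{-\psi}\) is bounded below, and the
Hodge metric on \(\bigwedge^cT_{\PP^n}\) dominates a smooth metric by Lemma
\ref{lem-metric}(ii). Hence \(s\) is locally square integrable there in the usual
sense, and it extends holomorphically to \(\PP^n\times(\Delta\smallsetminus0)\). But
\(H^0(\PP^n,\Omega^z_{\PP^n}(z))=0\) for \(z\geq1\) by Bott's formula. This is a
contradiction.
\end{proof}

\begin{corollary}\label{cor-gauss}
Every rational point of \(\Sk(X)\) restricts to a Gauss valuation \(v_y\).
\end{corollary}

\begin{proof}
After a base change the point is \(\ord_E\), with \(E\) of multiplicity one. The
function \(\ell\mapsto\ord_E(\ell/x_0)\) defines a norm on the linear forms over
\(\C((t))\). So the linear forms over \(K\) on which it is non-negative make up a
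lattice over \(\cO_{C,0}\). Let \(y_0,\dots,y_n\) be a basis. Every nonzero complex
linear combination of the \(y_i/x_0\) has order zero along \(E\). Thus in the
coordinates \(y\), the image of \(E\) lies in no hyperplane. By Proposition
\ref{prop-linear} it is all of \(\PP^n\), so \(\ord_E\) restricts to \(v_y\).
\end{proof}

\begin{example}\label{ex-conic}
Triviality of the canonical bundle would not be enough. The surfaces
\(\{x_0x_2-x_1^2=tx_3\}\subseteq\PP(1,1,1,2)\) form a degeneration of \(\PP^2\) to
\(\PP(1,1,4)\). Their double covers branched along a general sextic are K3 surfaces
degenerating to a nodal unigonal K3 surface \cite{Shah}. The skeleton is a point,
whose center in the coordinates \(x_0,x_1,x_2\) is a conic. Its restriction to the
plane agrees with \(v_x\) on linear forms but is not \(v_x\), so it is not monomial
in any coordinates.
\end{example}

\section{Toric Coordinates on the Base}

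So far the coordinates depend on the point of the skeleton. To remove this
dependence we record the period map by a tuple of forms, as Hashizume and Hattori
\cite{HH} do for fibrations over curves, and apply invariant theory. For the
relation between integral models of forms and Gauss valuations, see also \cite{SW}.

Let \(\theta_1,\dots,\theta_r\) be as in the introduction. For a polarized Abelian
variety \(A\), each \(\theta_j(A)\) lies in \(H^0(A,K_A)^{\otimes k}\). Put
\(\|\theta\|^2=\sum\|\theta_j(A)\|^2\). By reduction theory, \(\|\theta\|\) is
bounded below by a positive constant, and it grows at most like a power of the
logarithm in any family over a punctured disk. Define \(P=(P_1,\dots,P_r)\) by
\[
\theta_j(X_b)=P_j(b)\,(\sigma^n/\Omega)^{\otimes k},
\]
so that
\begin{equation}\label{eq-P}
\|\theta\|=|P|\cdot\|\sigma^n/\Omega\|^k .
\end{equation}
Each \(P_j\) is rational and homogeneous of degree \(k(n+1)\). By Lemma
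\ref{lem-metric}(ii), it grows at most logarithmically along the discriminant for
\(t\neq0\). So it is a polynomial.

Thus \(P\in M(K)\), where \(M\) is the space of \(r\)-tuples of forms of degree
\(k(n+1)\). The group \(G=\mathrm{SL}_{n+1}\) preserves \(\Omega\), so a change of
coordinates \(g\in G(\ol K)\) replaces \(P\) by \(gP\). Every Gauss valuation is
obtained by such a change, and we will only use these.

\begin{lemma}\label{lem-integral}
For coordinates \(x\), the following are equivalent.
\begin{itemize}
\item[(i)] \(v_x\in f(\Sk X)\).
\item[(ii)] For general \(b\in\PP^n(\C)\), the norm of \(\sigma^n/\Omega\) at
\((b,t)\) is bounded below as \(t\to0\).
\item[(iii)] \(P\in M(O)\).
\end{itemize}
If they hold, the reduction \(\ol P\in M(\C)\) is nonzero.
\end{lemma}

\begin{proof}
Take an adapted model. Condition (i) says that some essential component dominates
\(\PP^n\). For general \(b\), every stratum of \(\cX_0\) is smooth over \(b\) or
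misses it. So \(F^{-1}(b\times\Delta)\) is a normal crossing model of a family of
Abelian varieties. On it \(\sigma^n/\Omega\) is a relative logarithmic form, which
vanishes exactly along the inessential components.

If (i) fails, its norm is \(O(|t|^\epsilon)\) for some \(\epsilon>0\). Then
\(P(b)\) has a pole by \eqref{eq-P}. If (i) holds, its norm lies between a positive
constant and a power of \(\Lt\). Then \(|P(b)|\) lies between two powers of \(\Lt\),
so \(P(b)\) has order zero.
\end{proof}

\begin{lemma}\label{lem-lc}
Suppose that \(v_x\in f(\Sk X)\), and let \(D\) be a general linear combination of
the \(\ol P_j\). Then \((\PP^n,\frac1k\operatorname{div}D)\) is log canonical. It is
klt on any open set which misses the centers of the other points of \(f(\Sk X)\).
\end{lemma}

\begin{proof}
The measure \(|t|^{2\gamma-2}|\sigma^n\wedge dt|^2\) is integrable near \(\cX_0\)
for all \(\gamma>0\). By \eqref{eq-P}, its direct image dominates a constant times
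\(|t|^{2\gamma-2}|P|^{-2/k}|\Omega\wedge dt|^2\). So \(\PP^n\times C\), with the
central fiber and the ideal \((P_1,\dots,P_r)^{1/k}\), is log canonical near
\(t=0\). Adjunction and Bertini's theorem give the first claim.

Let \(g\) be one of the nonzero \(\ol P_j\). Over an open set as in the second
claim, every divisor on a log resolution along which \(\sigma^n\wedge dt/t\) has a
pole dominates \(\PP^n\), so \(g\) does not vanish on it. We may therefore insert a
factor \(|g|^{-2\epsilon}\) above, with \(\epsilon>0\) independent of \(\gamma\).
Since \(g\) vanishes on the common zeros of the \(\ol P_j\), the pair is klt there.
\end{proof}

\begin{theorem}\label{thm-toric}
After a finite base change, there are coordinates \(x\) and a rational convex
polytope \(\Sigma\) such that \(f(\Sk X)=\{v_{x,a}:a\in\Sigma\}\). More precisely,
\(\Sigma\) is a neighborhood of \(0\) in the real cocharacter space of a diagonal
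torus \(T\subseteq G\) which fixes the reduction \(\ol P\).
\end{theorem}

\begin{proof}
By Lemma \ref{lem-dim}, Corollary \ref{cor-gauss}, and Lemma \ref{lem-integral}, we
can choose coordinates with \(P\in M(O)\). There is a one-parameter subgroup
\(\lambda\) of \(G\) such that \(\lim_{s\to0}\lambda(s)\ol P\) exists and has a
closed orbit \cite{Kem}. For small rational \(\epsilon>0\), the point
\(\lambda(t^\epsilon)P\) is integral and reduces to this limit. So we may assume
that \(\ol P\) has a closed orbit. Its stabilizer \(H\) is then reductive.

We claim that the identity component \(T\) of \(H\) is a torus. Otherwise \(H\)
contains an additive group. Birationally \(\PP^n\) is then \(\mathbb A^1\times V\),
with this group translating the coordinate \(u\) of \(\mathbb A^1\). The rational
pluricanonical form \(\Omega^k/D\) is invariant, so it is \(du^k\) times a form on
\(V\). It has a pole of order \(2k\) along \(u=\infty\), which contradicts Lemma
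\ref{lem-lc}.

Luna's slice theorem \cite{Luna} provides an \(H\)-stable affine subvariety
\(S\ni\ol P\) such that \(S/\!/H\to M/\!/G\) is \'etale and
\[
G\times^HS\simeq (S/\!/H)\times_{M/\!/G}M .
\]
The ring \(O\) is Henselian with residue field \(\C\). So the image of \(P\) in
\((M/\!/G)(O)\) lifts to an \(O\)-point of \(S/\!/H\) through the class of
\(\ol P\). Fix this lift. It determines a lift of each integral translate \(gP\) to
an \(O\)-point of \(G\times^HS\), and hence an \(O\)-point \(\zeta_g\) of \(G/H\).
Over \(\ol K\) we have \(\zeta_g=g\zeta_1\).

Since \(G\to G/H\) is smooth, its \(O\)-points surject onto those of \(G/H\). After
a change of coordinates in \(G(O)\) reducing to the identity, we may assume that
\(\zeta_1\) is the identity coset. Then
\[
gP\in M(O)\quad\Longrightarrow\quad g\in G(O)\,H(\ol K)=G(O)\,T(\ol K).
\]
Diagonalize \(T\) by a constant change of coordinates. Elements of \(G(O)\) do not
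change a Gauss valuation. So by Corollary \ref{cor-gauss} and Lemma
\ref{lem-integral}, every rational point of \(\Sk(X)\) restricts to \(v_{x,a}\) for
a rational cocharacter \(a\) of \(T\). By continuity, every point of \(\Sk(X)\)
restricts to \(v_{x,a}\) for a real cocharacter \(a\).

The resulting set \(\Sigma\) of weights is a compact rational polyhedral set. Write
\(P_j=\sum c_{j,I}x^I\) and normalize \(\sum a_i=0\). By Lemma \ref{lem-integral},
the rational points of \(\Sigma\) are cut out by the inequalities
\[
\val(c_{j,I})+\langle I,a\rangle\geq0 .
\]
So \(\Sigma\) is a convex polytope. As \(T\) fixes \(\ol P\), these inequalities
hold for all small cocharacters of \(T\).
\end{proof}

By a minimal model we mean a normal projective extension \(\mathcal Y\to C\) of the
family such that \((\mathcal Y,\mathcal Y_{0,\mathrm{red}})\) is log canonical and
\(K_{\mathcal Y}+\mathcal Y_{0,\mathrm{red}}\sim_\Q0\) over \(C\).

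\begin{corollary}\label{cor-base}
Suppose that \(f\) extends to a morphism from a minimal model \(\mathcal Y\) onto a
normal variety \(\mathcal B\), projective over \(C\). After a finite base change and
normalization, \(\mathcal B\) is a toric scheme over \(\cO_{C,0}\). In type I it is
projective space over \(\cO_{C,0}\).
\end{corollary}

\begin{proof}
The hypotheses are preserved by normalized base change, so we may use the
coordinates of Theorem \ref{thm-toric}. The divisor of \(\sigma^n\), viewed as a log
canonical form on \(\mathcal Y\), is a multiple of the central fiber. Since the pair
is log canonical, every component of \(\mathcal Y_0\) defines a point of \(\Sk(X)\).
Each component of \(\mathcal B_0\) is dominated by one of these, so its valuation is
\(v_{x,a_i}\) for some \(a_i\in\Sigma\).

An ample divisor on \(\mathcal B\) is linearly equivalent to a multiple of the
closure of \(\{x_0=0\}\) plus a vertical divisor. The sections of its multiples are
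therefore the forms satisfying lower bounds on the \(v_{x,a_i}\). These are spanned
by monomials \(t^jx^I\), so the section ring is toric. In type I the skeleton is a
point by Lemma \ref{lem-dim}, and the section ring is a Veronese subring of a
polynomial ring.
\end{proof}

\section{Limits of the Period Map}

We keep the notation of Theorem \ref{thm-toric}, and put \(d=\dim\Sigma=\dim T\).

We first recall how a family of polarized Abelian varieties degenerates along a
smooth divisor \(\{t=0\}\) with unipotent monodromy \cite{Sch,FC}. In a suitable
basis the period matrix is holomorphic, apart from a term \(\frac{\log t}{2\pi i}Q\)
in a block of size \(\tau\). Here \(\tau\) is the toric rank, and \(Q\) is constant
and positive definite. The normalized differentials frame the canonical extension
\(\ol\cH\), and one reads off the following.
\begin{itemize}
\item The sections of \(\ol\cH\) are those whose norm grows at most logarithmically.
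The sections of \(\ol\cH^\vee\) have bounded norm. A generator of \(\det\ol\cH\) has
squared norm comparable to \(\Lt^\tau\).
\item The vanishing cycles form a local system \(\Lambda\) of lattices of rank
\(\tau\), spanning a subbundle of \(\ol\cH^\vee\). On \(\Lambda_\C\), the function
\(\Lt\cdot\|\delta\|^2\) converges to a flat positive definite Hermitian form. In
particular \(\Lambda\) has finite monodromy.
\item The annihilator of \(\Lambda\) in \(\ol\cH|_{t=0}\) is the Hodge bundle of the
Abelian part of the limit. On it the norms converge to the Hodge norm of that part.
\end{itemize}

\begin{lemma}\label{lem-bound}
Suppose that \(v_y\in f(\Sk X)\). After a base change, \(\sigma\) induces an
isomorphism \(T_{\PP^n}\simeq\ol\cH\) along a dense Zariski open subset \(U\) of the
central fiber. Moreover \(\omega_t\geq c\,\omega_{FS}\) for all small \(t\neq0\),
where \(\omega_{FS}\) is the Fubini--Study metric of the coordinates \(y\) and
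\(c>0\) is a constant.
\end{lemma}

\begin{proof}
Make the monodromy around the central fiber unipotent, and take an adapted model.
Near a general point of the central fiber, a vector field on \(\PP^n\) lifts locally
to a relative logarithmic vector field on \(\cX\). Its contraction with \(\sigma\)
is a logarithmic one-form on the fibers, and so lies in \(\ol\cH\). The determinant
of the resulting map is generically nonzero on the central fiber, by Lemma
\ref{lem-integral}(ii). This proves the first claim.

For a local function \(g\), it follows that \(\|dg\|^2\) is bounded on compact
subsets of \(U\), uniformly in \(t\). Every point of \(\PP^n\) is the center of a
closed polydisk \(\Delta_1\times\Delta'\) with
\(\partial\Delta_1\times\Delta'\subseteq U\). For fixed \(t\), Lemma
\ref{lem-metric}(ii) shows that \(\|dg\|^2\) extends to a plurisubharmonic function
across the discriminant. The maximum principle now gives a uniform bound on the
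whole polydisk.
\end{proof}

\begin{proposition}\label{prop-blocks}
The coordinates \(x\) fall into \(d+1\) blocks, and \(T\) is the identity component
of the group of matrices in \(G\) which are scalar on each block.
\end{proposition}

\begin{proof}
Group the coordinates according to their \(T\)-weights. The distinct weights span an
affine space of dimension \(d\), and we must show that there are only \(d+1\) of
them. Rational affine functions on the set of weights, modulo constants, are the
rational cocharacters of \(T\).

Suppose that there are more than \(d+1\) weights. Perturbing a strictly convex
function, we find a rational function \(a\) on the weights which is not affine, and
whose lower convex hull has every weight as a vertex. For each cell of the
corresponding subdivision, there is a rational affine function \(\ell\leq a\) which
agrees with \(a\) on that cell. After scaling \(a\), all these \(\ell\) lie in
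\(\Sigma\).

Consider the points with \(x_i=t^{a_i}b_i\), for fixed general \(b\). In the
coordinates \(t^{-\ell_i}x_i\) they converge, and the coordinates belonging to the
cell are nonzero in the limit. By Lemma \ref{lem-bound}, the form \(d\log(x_i/x_j)\)
has bounded norm at these points whenever the weights of \(x_i\) and \(x_j\) lie in
a common cell. The cells connect all the weights, so this holds for all \(i\) and
\(j\). Hence the coordinates \(t^{-a_i}x_i\) satisfy Lemma \ref{lem-integral}(ii).
Then \(a\in\Sigma\), which is impossible because \(a\) is not affine.
\end{proof}

\begin{lemma}\label{lem-rank}
At every rational point of the relative interior of \(\Sigma\), the reduction of
\(P\) is \(\ol P\), and the general fiber has toric rank \(\tau\geq n\nu-d\).
\end{lemma}

\begin{proof}
Rescaling by \(T(\ol K)\) does not change the \(T\)-invariant part of \(P\). At an
interior point, all other terms have positive valuation. This gives the first claim.

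By Lemma \ref{lem-dim}, the fiber of \(\Sk(X)\to\Sigma\) over some rational point
\(a\) has dimension at least \(n\nu-d\). In a model adapted to the coordinates
\(t^{-a_i}x_i\), this fiber is the union of the simplices whose strata dominate
\(\PP^n\). So at least \(n\nu-d+1\) essential components meet in
\(F^{-1}(b\times\Delta)\) for general \(b\). Thus
\(\|\sigma^n/\Omega\|^2\gtrsim\Lt^{n\nu-d}\), and the toric rank at \(a\) is at
least \(n\nu-d\).

Finally, moving from \(a\) into the interior shows that \(\ol P\) lies in the orbit
closure of the reduction at \(a\). The toric rank is determined by the image in the
Satake compactification, where it can only increase under specialization.
\end{proof}

We need the classification of smooth quotients of Abelian varieties.

\begin{proposition}[\cite{AL,ALQ}]\label{prop-AL}
Let \(W\) be a finite group of automorphisms of an Abelian variety \(Y\) which fixes
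the origin and no nonzero tangent vector there. If \(Y/W\) is smooth, then \((Y,W)\)
is a product of pairs of the following forms, with \(E\) an elliptic curve:
\begin{itemize}
\item \(\mathfrak S_{m+1}\) acting on \(\ker(E^{m+1}\to E)\);
\item \(\mu^m\rtimes\mathfrak S_m\) acting on \(E^m\), for a nontrivial group
\(\mu\) of automorphisms of \(E\);
\item one group of order \(16\) acting on a surface.
\end{itemize}
\end{proposition}

If the tangent representation is defined over \(\Q\), then \(\mu=\{\pm1\}\) and the
last case does not occur. So \(Y\to Y/W\) is a product of Weyl covers.

\begin{theorem}\label{thm-limits}
Suppose that the degeneration has type II or III, and that \(0\) is a general
rational point of the relative interior of \(\Sigma\). Then
\(\ol P_j=c_j(D_0\cdots D_d)^{k/2}\), where \(D_i\) is a Weyl form in the \(i\)-th
block of coordinates and the \(c_j\) are constants, not all zero. In type III we
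have \(d=\tau=n\). In type II we have \(\tau=n-d\), and the monodromy group of
\(\Lambda\) is the product of the Weyl groups of the \(D_i\).
\end{theorem}

\begin{proof}
In type III, Lemma \ref{lem-rank} gives \(n\geq\tau\geq2n-d\). So \(d=\tau=n\). The
only monomial of degree \(k(n+1)\) fixed by the diagonal torus is
\((x_0\cdots x_n)^k\), and we are done.

Now assume that we are in type II. Let the blocks have sizes \(n_i+1\), and let
\(U'\subseteq\PP^n\) be the set where no block vanishes entirely. Then
\[
U'/T=B':=\PP^{n_0}\times\cdots\times\PP^{n_d},\qquad\dim B'=n-d.
\]
We take the set \(U\) of Lemma \ref{lem-bound} inside \(U'\). Let \(h\) be an
equation over \(K\) for a hypersurface containing the discriminant. The generality
we require is that \(a\mapsto v_{x,a}(h)\) be affine on \(\Sigma\) near \(0\). Then,
after scaling \(h\), its reduction is a \(T\)-eigenvector. We may assume that this
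reduction has no zeros on \(U\).

\smallskip\noindent
\emph{Step 1: the vector fields of \(T\) have bounded norm.} Let \(\lambda\) be a
one-parameter subgroup of \(T\), with vector field \(\xi\), and let \(b\in U\). For
some \(\epsilon>0\) and all small \(t\), the points \(\lambda(e^\zeta)b\) with
\(|\operatorname{Re}\zeta|\leq R:=\epsilon\Lt\) avoid the discriminant of \(X_t\).
The period map on this strip is distance decreasing. So on the disk
\(|\zeta|\leq R/2\), the Hodge metric is uniformly comparable to a flat one. This
disk covers the orbit of \(b\) at most \(O(R)\) times. The mean value inequality and
Lemma \ref{lem-metric}(iii) give
\[
\|\xi\|^2(b,t)\lesssim\frac1{R^2}\int_{|\zeta|\leq R/2}\|\xi\|^2
\lesssim\frac1R\int_{\lambda(\C^*)b}\omega_t\lesssim1 .
\]

\smallskip\noindent
\emph{Step 2: a flat frame on \(B'\).} For a vanishing cycle \(\delta\), the period
\(\int_\delta\sigma\) is a closed one-form on the base. Let \(\alpha_\delta\) be its
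value at \(t=0\). By Lemma \ref{lem-bound}, these multivalued forms span a subbundle
of rank \(\tau\) on \(U\). Since \(\|\delta\|\to0\), Step 1 gives
\(\alpha_\delta(\xi)=0\). Hence \(\tau\leq n-d\), and equality holds by Lemma
\ref{lem-rank}.

Being closed, the \(\alpha_\delta\) descend to a multivalued coframe on a dense open
subset of \(B'\). Its monodromy is the finite monodromy group \(W\) of \(\Lambda\).
Let \(w_1,\dots,w_\tau\) be the dual vector fields. They commute.

We claim that \(w_i(g)\) is locally bounded for every local holomorphic function
\(g\) on \(B'\). Indeed, as a section of \(\ol\cH^\vee\), the pullback of \(dg\) is
\(\sum w_i(g)\delta_i+O(t)\). So \(\Lt\cdot\|dg\|^2\) converges, uniformly on
compact subsets of \(U\), to a fixed positive definite form in the \(w_i(g)\). The
maximum principle, used as in Lemma \ref{lem-bound}, proves the claim.

\smallskip\noindent
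\emph{Step 3: the limit of the period map is constant.} Let \(\xi_1,\dots,\xi_d\) be
a basis of the vector fields of \(T\). They give a basis of one-forms on the Abelian
part \(A_b\) of the limit. The anti-pluricanonical section
\[
D=(\xi_1\wedge\cdots\wedge\xi_d\wedge w_1\wedge\cdots\wedge w_\tau)^k
\]
is \(T\)-invariant, and it is single valued because \(k\) is even. Let \(\theta'_j\)
be the restriction of \(\theta_j\) to the boundary stratum containing \(A_b\). Up to
a constant, the definition of \(P_j\) gives
\[
|\ol P_j/D|=\|\theta'_j(A_b)\|\big/\|\xi_1\wedge\cdots\wedge\xi_d\|^k .
\]
The numerator grows at most logarithmically on punctured disks. The denominator is
locally bounded below on \(U'\), by Lemma \ref{lem-bound}. So \(\ol P_j/D\) extends
to a holomorphic function on \(B'\), and is a constant \(c_j\).

The center of \(v_{x,a}\) misses \(U'\) for every nonzero \(a\in\Sigma\), by
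Proposition \ref{prop-blocks}. Lemma \ref{lem-lc} therefore shows that
\((B',\frac1k\operatorname{div}D)\) is klt. In particular
\(w_1\wedge\cdots\wedge w_\tau\) vanishes to order less than one along every divisor
of \(B'\).

\smallskip\noindent
\emph{Step 4: the cover is an Abelian variety.} Work near a general point of a
divisor \(\{u=0\}\) of \(B'\), and diagonalize the local monodromy. By Step 2 we can
write \(w_i=u^{e_i}w'_i\), with \(e_i\in[0,1)\) and \(w_i'\) holomorphic. By Step 3
we have \(\sum e_i<1\), and the \(w_i'\) form a frame. The monodromy is real, and a
pair of conjugate non-real eigenvalues would contribute \(1\) to this sum. So either
all \(e_i\) vanish, or \(e_1=\frac12\) and the others vanish. In the second case,
\([w_1,w_i]=0\) gives
\[
w_i(u)\,w_1'=2u\,[w_1',w_i]\qquad(i>1).
\]
Thus the \(w_i\) with \(i>1\) are tangent to the divisor, and \(w_1'\) is transverse
to it. It follows that the \(w_i\) form a holomorphic frame on the double cover with
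coordinate \(u^{1/2}\).

Let \(Y\to B'\) be the normal Galois cover with group \(W\) which trivializes
\(\Lambda\). We have shown that \(T_Y\) is trivial, that the inertia groups along
divisors are generated by reflections, and that \(\operatorname{div}D\) is \(k/2\)
times the branch divisor. So \(Y\) is klt. A klt variety with locally free tangent
sheaf is smooth \cite[Theorem 6.1]{GKKP}. Hence \(Y\) is an Abelian variety, and
\(W\) acts on its vector fields through the rational representation
\(\Lambda^\vee_\Q\).

\smallskip\noindent
\emph{Step 5: the cover is a product of Weyl covers.} Since \(B'\) is simply
connected, \(W\) is generated by reflections. Since \(B'\) has no holomorphic
one-forms, \(W\) fixes no nonzero vector. A Coxeter element \(\gamma\in W\) then has
no eigenvalue \(1\), so it fixes some point \(y\in Y\). The stabilizer \(W_y\) is a
reflection group, because \(B'\) is smooth. Therefore \(\gamma\) is a product of
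\(\tau\) reflections of \(W_y\). Any \(\tau\) reflections whose product is a Coxeter
element generate \(W\), since the Hurwitz action on such factorizations is
transitive \cite[Proposition 1.6.1]{Bes}. So \(W_y=W\).

By Proposition \ref{prop-AL}, the map \(Y\to B'\) is a product of Weyl covers. The
factors of a product of projective spaces are unique up to order, so these are
covers of the \(\PP^{n_i}\) with \(n_i>0\). Finally, \(D\) is \(T\)-invariant, so it
has degree \(k(n_i+1)\) in the \(i\)-th block. It is therefore a constant times
\((D_0\cdots D_d)^{k/2}\).
\end{proof}

\begin{example}
For \(n=1\), the product \(D_0\cdots D_d\) is either \(x_0^2x_1^2\) or a quartic
with distinct roots. The corresponding Weierstrass coefficients are proportional to
its square and its cube. These are the two boundary curves of \cite[\S7]{OO}.

For \(n=2\), there are four possibilities in type II:
\begin{itemize}
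\item the square of a triangle;
\item a double line together with four concurrent lines;
\item the dual of a smooth cubic, with monodromy \(\mathfrak S_3\);
\item a conic together with four of its tangent lines, with dihedral monodromy of
order eight.
\end{itemize}
This list holds for every hyperk\"ahler fourfold. It may be compared with the four
families of type II degenerations of K3 surfaces of degree two found by Shah
\cite{Shah}.
\end{example}

\end{document}
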